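\documentclass[a4paper,oneside,leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\A{\mathbb{A}}
\newcommand\FF{\mathcal{F}}
\newcommand\C{\mathcal{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\UU{\mathcal{U}}
\newcommand\BO{\mathbf{\Omega}}
\newcommand\ii{\imath}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{nteo}{Theorem}
\newtheorem*{ncorollary}{Corollary}
\newtheorem*{nobs}{Remark}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{corollary}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[teo]{Definition}
\newtheorem{ej}[teo]{Example}

\title{The components of the space of foliations\\ in large dimension}
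\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the holomorphic foliations of a given degree and codimension on $\PP^n$ are pullbacks from finitely many weighted projective spaces, which do not depend on $n$. For large $n$, the irreducible components of the space of foliations correspond bijectively to a finite list of families on these spaces, which we characterize intrinsically. As an application, we prove that foliations on smooth complete intersections of large dimension extend to the ambient space and have the same list of components.
\end{abstract}

\section{Introduction}

Since the work of Jouanolou, a central problem on holomorphic foliations has been to find the irreducible components of the space $\FF_q(\PP^n,e)$ of codimension $q$ foliations defined by a section of $\Omega^q_{\PP^n}(e)$. We call $e$ the \textit{weight} of such a foliation; its classical degree is $e-q-1$. The answer is known in degree at most one \cite{J,LPT} and, for $q=1$, in degree two \cite{CL}. See \cite{CLP} for degree three. In arbitrary degree, components have been found by means of stability theorems, which start from a given family and show that it is preserved by small deformations. Such theorems say nothing about the remaining components. This article describes all the components, for any $q$ and $e$, once $n$ is large.

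Our starting point is the work of Cukierman and Pereira \cite{CP} and of Velazquez \cite{V}, where linear pullbacks of suitable split foliations are shown to fill out components on projective spaces and on toric varieties. Components made of non-linear pullbacks from ordinary or weighted projective spaces appear in \cite{CLE,CPV,CSL,GMQV}. In Section 3.1 we prove a statement in the opposite direction.

\begin{nteo}\label{T1}
For all $q$ and $e$ there is an integer $M$ such that, for any $n$, every $[\omega]\in\FF_q(\PP^n,e)$ can be written as $\omega=F^*\alpha$, where
\[F=(f_1:\dots:f_m):\PP^n\dashrightarrow\PP(a_1,\dots,a_m),\qquad m\le M,\quad \deg f_i=a_i\le e,\]
is dominant and $\alpha$ defines a foliation of weight $e$ on $\PP(a_1,\dots,a_m)$.

More generally, suppose that $\omega$ defines a codimension $q$ foliation on a smooth complete toric variety, and that its coefficients in Cox coordinates have total degree at most $e-q$. Then $\omega=(f_1,\dots,f_m)^*\alpha$ for $m\le M$ algebraically independent homogeneous elements $f_i$ of the Cox ring and an integrable polynomial form $\alpha$ on $\CC^m$.
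\end{nteo}

By a theorem of Araujo and Druel \cite[Theorem 1.5]{AD}, a foliation of weight $e$ on $\PP^n$ is a rational pullback from some variety of dimension at most $e-1$. The point of Theorem \ref{T1} is that the $f_i$ are subject to no equations. They can be deformed freely without changing the weight, and this gives access to the components.

We say that a foliation on a weighted projective space $\PP(a)$ is a \textit{cone} if, in suitable homogeneous coordinates, it does not involve one of the variables. It is \textit{non-extendable} if its only extensions of the same weight to larger weighted projective spaces are cones over it (see Section 2.3). An irreducible component $\C$ of $\FF_q(\PP(a),e)$ is \textit{primitive} if its very general member is non-extendable and is not a cone. Let $P_n(\C)\subseteq\FF_q(\PP^n,e)$ be the closure of the set of foliations $[F^*\alpha]$ with $[\alpha]\in\C$ and $\deg f_i=a_i$. In Section 3.2 we prove our main result.

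\begin{nteo}\label{T2}
Fix $q$ and $e$. On all weighted projective spaces together there are only finitely many primitive components $\C_1,\dots,\C_r$. For every $n$, each irreducible component of $\FF_q(\PP^n,e)$ is one of the $P_n(\C_i)$. Moreover, there is an integer $N=N(q,e)$ such that, for $n\ge N$, the sets
\[P_n(\C_1),\dots,P_n(\C_r)\]
are pairwise distinct and are exactly the irreducible components of $\FF_q(\PP^n,e)$.
\end{nteo}

Thus in large dimension every component is a pullback component, it has a unique primitive model, and the classification does not depend on $n$. In Section 3.3 we show that the same list governs complete intersections.

\begin{nteo}\label{T3}
For all $q$, $e$ and $c$ there is an integer $N'$ with the following property. Let $X\subseteq\PP^{n+c}$ be a smooth complete intersection of dimension $n\ge N'$ and of any multidegree. Then every element of $\FF_q(X,e)$ is the restriction of an element of $\FF_q(\PP^{n+c},e)$, and restriction induces a bijection between the irreducible components of these two spaces.
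\end{nteo}

For $q=1$, results of this kind were known when the equations of $X$ have large degree compared with $e$ \cite{Fi}, and for foliations of degree zero \cite{ACM} or one \cite{FKLM}. See \cite{PV} for other extension criteria. Some bound on the dimension is needed, because the quadric threefold has a component which does not come from $\PP^4$ \cite{LPT}.

Finally, in Section 3.4 we return to split foliations and obtain non-linear pullback components in every codimension.

\begin{ncorollary}
Let $\C$ be an irreducible component of $\FF_q(\PP(a),e)$. Suppose that for some $[\alpha]\in\C$ one of the affine forms $\alpha$, $d\alpha$ has locally free kernel and vanishes only in codimension at least $3$. Then $P_n(\C)$ is an irreducible component of $\FF_q(\PP^n,e)$ for every $n\ge N(q,e)$.
\end{ncorollary}

The method comes from the solution of Stillman's conjecture. Theorem \ref{T1} is an analogue for integrable forms of the small subalgebra theorem of Ananyan and Hochster \cite{AH}, and we prove it by adapting the ultraproduct argument of Erman, Sam and Snowden \cite{ESS} to the de Rham algebra. The mere fact that the number of components is eventually constant could also be deduced from Draisma's noetherianity theorem \cite{Dr}; the content of Theorem \ref{T2} is their identification. Our use of minimal parametrizations is in the spirit of \cite{BDES1}, and one step relies on a theorem of Bik, Draisma, Eggermont and Snowden on limits \cite{BDES2}.

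\begin{nobs}
The proofs do not give explicit values for $M$, $N$ and $N'$, nor do they enumerate the primitive components. In particular, they do not recover the explicit ranges of $n$ in the stability theorems quoted above.
\end{nobs}

\section{Preliminaries}

We work over $\CC$ and fix integers $q\ge1$ and $e\ge q+1$. Parameter spaces carry their reduced structure. A property holds at a \textit{very general} point of an irreducible variety if it holds outside countably many proper closed subsets.

\subsection{Foliations on weighted projective spaces}

A $q$-form $\omega$ on a manifold is \textit{integrable} if it can be written as $g\,du_1\wedge\dots\wedge du_q$ near each point outside its zero set $S(\omega)$. Any pullback of an integrable form is integrable. By \cite{dM}, integrability is equivalent to the equations
\begin{equation}\label{int}
\ii_v\omega\wedge\omega=0,\qquad \ii_v\omega\wedge d\omega=0\qquad\text{for all $(q-1)$-vectors }v.
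\end{equation}

For a tuple $a=(a_1,\dots,a_m)$ of positive integers, considered up to order, let $\A_a$ be the affine space with coordinates $x_i$ of weight $a_i$. We give $dx_i$ the weight of $x_i$, and write $R=\sum a_ix_i\frac{\partial}{\partial x_i}$ for the radial vector field. The $a_i$ need not be coprime. The coordinates of $\CC^{n+1}$ have weight one, and those of $\A_{a,b}=\A_a\times\A_b$ are denoted $(x,y)$. A \textit{map} between such spaces always means a polynomial map which preserves weights. The maps $\A_b\to\A_a$ form a finite dimensional vector space.

Let $I(a)$ be the closed cone of integrable polynomial $q$-forms $\alpha$ on $\A_a$ which are homogeneous of weight $e$ and satisfy $\ii_R\alpha=0$. Pullback by a map $\A_b\to\A_a$ sends $I(a)$ to $I(b)$. Let $I^\circ(a)$ be the open subset where $\codim S(\alpha)\ge2$. Its complement consists of the forms divisible by a non-constant homogeneous polynomial. By definition,
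\[\FF_q(\PP(a),e)=I^\circ(a)/\CC^*.\]
Its irreducible components correspond to the components of $I(a)$ which meet $I^\circ(a)$. For $\CC^{n+1}$ we write $I_n$ and $I_n^\circ$, and we recover the usual space $\FF_q(\PP^n,e)$.

By Nakayama's lemma, a map $\A_a\to\A_a$ is an automorphism if and only if its differential at the origin is invertible. Hence the automorphism group is connected, and it preserves each component of $I(a)$. A form $\alpha\in I(a)$ is a \textit{cone} if, after an automorphism, it involves neither $x_i$ nor $dx_i$ for some $i$.

\begin{lema}\label{endo}
Let $E:\A_a\to\A_a$ be a map which is not an automorphism.
\begin{enumerate}
\item $E$ factors through a space $\A_b$ of smaller dimension.
\item If $\alpha\in I(a)$ and $E^*\alpha=\alpha$, then $\alpha$ is a cone.
\end{enumerate}
\end{lema}
\begin{proof}
After a linear change in the target, some component $E_i$ has no linear term, and so depends only on the variables of weight less than $a_i$. These variables, together with the $E_j$ such that $j\ne i$ and $a_j\ge a_i$, define a map with $m-1$ components through which $E$ factors.

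For the second claim, let $T=\CC[x]$. The Fitting decompositions of $E^*$ on the graded pieces give $T=T'\oplus J$, where $T'=\bigcap_k\operatorname{im}(E^*)^k$ is a subalgebra and $J=\bigcup_k\ker(E^*)^k$ is a non-zero ideal. Choose homogeneous coordinates each of which lies in $T'$ or in $J$. Those in $T'$ generate $T'\simeq T/J$, so they are not all the coordinates. For large $k$, the form $\alpha=(E^k)^*\alpha$ involves only them.
\end{proof}

\subsection{Differential forms in many variables}

The next lemma is the supercommutative version of the polynomiality criterion in \cite[Section 2.1]{ESS}. The proof is theirs, and we repeat it to account for odd elements.

\begin{lema}\label{crit}
Let $B$ be a supercommutative algebra over a field $K$ of characteristic zero, graded by an abelian group on which the parity and an integer weight are given by homomorphisms. Suppose that $B=K\oplus B_+$, where $B_+$ is the part of positive weight, and that for each non-zero homogeneous $x\in B_+$ there is a homogeneous superderivation $\partial$ of negative weight with $\partial x\ne0$. Then any set $\mathcal E$ of homogeneous elements lifting a basis of $B_+/B_+^2$ generates $B$ freely.
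\end{lema}
\begin{proof}
The set $\mathcal E$ generates $B$ by induction on the weight. To prove freeness we adjoin generators one at a time, in increasing weight. Suppose that the generators of weight less than $w$, together with some of weight $w$, freely generate a subalgebra $A$. Let $x$ be another generator of weight $w$, so $x\notin A$. We must exclude a homogeneous relation
\[c_kx^k+\dots+c_0=0,\qquad c_i\in A,\quad c_k\ne0,\]
where $k\le1$ if $x$ is odd. Take one of least weight. Every $\partial$ of negative weight sends $A$ and $x$ into $A$. If $c_k$ has positive weight, applying some $\partial$ with $\partial c_k\ne0$ gives a relation of smaller weight. So we may assume $c_k=1$. Since $x\notin A$, we have $k\ge2$, the element $x$ is even, and $kx+c_{k-1}\ne0$. Choose $\partial$ which does not kill the latter element. Applying it gives a relation of smaller weight with leading coefficient $\partial(kx+c_{k-1})$, a contradiction.
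\end{proof}

Consider a polynomial ring $S$ in finitely many variables of weight one, with a second grading by an abelian group $\Gamma$ for which the variables are homogeneous. We call an element \textit{bihomogeneous} if it is homogeneous for both gradings. The group $\Gamma$ is needed only for toric varieties, and is trivial otherwise.

Fix a non-principal ultrafilter $\UU$ on $\mathbb N$. ``For almost all $j$'' will mean for all $j$ in a member of $\UU$. Given a sequence $(S_j,\Gamma_j)$ as above, let
\[\BO=\bigoplus_{p,\,w,\,\gamma}\ \prod\nolimits_\UU\,(\Omega^p_{S_j})_{w,\gamma_j},\]
where $\prod_\UU$ denotes the ultraproduct, $p$ and $w$ are non-negative integers, and $\gamma=(\gamma_j)$ runs over $\prod_\UU\Gamma_j$. A sequence of $\Gamma_j$-homogeneous forms of bounded weight defines an element of $\BO$, which is zero if and only if almost all its terms are zero. The space $\BO$ is a supercommutative differential algebra over the field $K=\prod_\UU\CC$. Put $Q=\BO_+/\BO_+^2$, and let $Q^p$ be the image of the $p$-forms.

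\begin{prop}\label{free}
Let $\mathcal A$ be a set of homogeneous functions in $\BO$ lifting a basis of $Q^0$. Then $\BO$ is freely generated by a set of homogeneous elements with the following properties.
\begin{enumerate}
\item The generators which are functions are the elements of $\mathcal A$.
\item The generators which are $1$-forms are the $df$, for $f\in\mathcal A$, and the elements of a further set $\Theta$.
\item The $2$-forms $d\theta$, for $\theta\in\Theta$, are distinct generators.
\end{enumerate}
\end{prop}
\begin{proof}
A non-zero $p$-form with $p>0$ has non-zero contraction with some coordinate vector field, and a non-constant polynomial has a non-zero partial derivative. Choosing such an operator for each $j$, we see that $\BO$ satisfies the hypothesis of Lemma \ref{crit}.

The derivations $d$ and $\ii_R$ preserve $\BO_+$, so they act on $Q$. In weight $w$ we have $d\ii_R+\ii_Rd=w$. Therefore $0\to Q^0\to Q^1\to Q^2$ is exact. Let $\Theta$ lift a homogeneous basis of $Q^1/dQ^0$. The $d\theta$ are linearly independent in $Q^2$, so $\mathcal A\cup d\mathcal A\cup\Theta\cup d\Theta$ extends to a lifting of a basis of $Q$.
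\end{proof}

For a tuple $G=(g_1,\dots,g_c)$ of homogeneous polynomials of positive weights, set
\[\sigma(G)=\codim\{g_1=\dots=g_c=0,\ dg_1\wedge\dots\wedge dg_c=0\}.\]
The codimension is taken in the affine space. It is infinite when the set is empty, as happens for $c=0$.

\begin{lema}\label{strong}
Let $G_j$ be $c$-tuples of bihomogeneous elements of $S_j$, with weights independent of $j$. If $\sigma(G_j)\to\infty$, then the corresponding elements $g_1,\dots,g_c\in\BO$ are linearly independent in $Q^0$. In particular, they can be included in $\mathcal A$.
\end{lema}
\begin{proof}
Otherwise $\sum\lambda_ig_i=\sum_{l=1}^su_lv_l$, with $\lambda\in K^c$ non-zero and $u_l,v_l$ of positive weight. For almost all $j$ the same identity holds in $S_j$. The $dg_i$ are then dependent where all the $u_l$ and $v_l$ vanish, and so $\sigma(G_j)\le c+2s$.
\end{proof}

\begin{corollary}\label{factor}
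Let $F_n:\CC^{n+1}\to\A_a$ and $H_n:\CC^{n+1}\to\A_u$ be sequences of maps, with $\sigma(F_n)\to\infty$. For almost all $n$, the map $H_n$ factors through a dominant map of the form $(F_n,Y_n):\CC^{n+1}\to\A_{a,b}$. For such $n$, an equality $F_n^*\alpha=H_n^*\beta$ implies that $\alpha$ is a pullback of $\beta$.
\end{corollary}
\begin{proof}
Include the components of $F=(F_n)$ in $\mathcal A$. The components of $H=(H_n)$ are polynomials in these and in finitely many other elements $Y$ of $\mathcal A$. The product of the differentials of all these generators is non-zero. Hence, for almost all $n$, the map $(F_n,Y_n)$ is dominant and $H_n=G\circ(F_n,Y_n)$ for some map $G$. Pullback by a dominant map is injective on forms, so $F_n^*\alpha=H_n^*\beta$ gives $\alpha=G^*\beta$ on $\A_{a,b}$. Now restrict to $y=0$.
\end{proof}

By Bertini's theorem, a general map $F:\CC^{n+1}\to\A_a$ has $\sigma(F)\ge n+1$.

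We also need one result on limits. Let $\mathbf H_u$ be the inverse limit, under restriction, of the spaces of maps $\CC^{n+1}\to\A_u$. Its elements are tuples of possibly infinite homogeneous sums of monomials in $z_0,z_1,\dots$. Let $\mathbf W$ be the inverse limit of the spaces of $q$-forms of weight $e$ on $\CC^{n+1}$. A regular function on either space is a polynomial in finitely many coefficients. For an affine variety $B$ which is locally closed in $I(u)$, the pullback
\[\phi:B\times\mathbf H_u\longrightarrow\mathbf W,\qquad(\beta,H)\longmapsto H^*\beta,\]
is a morphism of affine $\mathbf{GL}$-varieties in the sense of \cite{BDES1}. The theorem on image closures of \cite{BDES2} says that each point in the closure of the image of such a morphism is a limit along a Laurent series point with bounded denominators. In our case it reads as follows.

\begin{teo}[Bik--Draisma--Eggermont--Snowden]\label{limit}
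Let $\omega\in\mathbf W$ lie in the Zariski closure of the image of $\phi$. Then there are a $\CC((t))$-point $\beta_t$ of $B$ and a series $H_t=\sum_{k\ge-s}t^kH_k$, with $H_k\in\mathbf H_u$, such that $H_t^*\beta_t$ has no pole at $t=0$ and takes the value $\omega$ there.
\end{teo}

\subsection{Extensions}

We regard forms on $\A_a$ as forms on $\A_{a,b}$ by means of the projection.

\begin{deff}
An \textit{extension} of $\alpha\in I(a)$ is a form $\beta\in I(a,b)$ whose pullback to $\{y=0\}$ is $\alpha$. It is \textit{trivial} if $\beta=G^*\alpha$ for a map $G:\A_{a,b}\to\A_a$ with $G(x,0)=x$. The form $\alpha$ is \textit{non-extendable} if all its extensions, for all $b$, are trivial. A component of $I(a)$ is \textit{primitive} if its very general member is non-extendable and is not a cone.
\end{deff}

\begin{lema}\label{open}
Let $\alpha\in I(a)$ be non-extendable. For each $b$ there is a Zariski neighbourhood $O\subseteq I(a)$ of $\alpha$ whose elements have only trivial extensions to $\A_{a,b}$. In particular, the very general member of any component through $\alpha$ is non-extendable.
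\end{lema}
\begin{proof}
Let $W$ be the space of $q$-forms of weight $e$ on $\A_{a,b}$ whose pullback to $\{y=0\}$ is zero. The scalings $y\mapsto\lambda y$ act on $W$ with positive exponents. They normalize the group $U$ of automorphisms $(G(x,y),y)$ with $G(x,0)=x$. The trivial extensions of $\alpha'\in I(a)$ form its $U$-orbit in $\alpha'+W$. Choose a scaling-invariant complement $\Sigma\subseteq W$ to the tangent space at $\alpha$ of the orbit of $\alpha$.

The morphism
\[U\times\Sigma\longrightarrow\alpha'+W,\qquad(g,\eta)\longmapsto g^*(\alpha'+\eta),\]
is a submersion at $(1,0)$ for $\alpha'=\alpha$, and hence for $\alpha'$ in a Zariski neighbourhood. Its image then contains a neighbourhood of $\alpha'$ and is scaling-invariant, so the morphism is surjective.

The set $(\alpha+\Sigma)\cap I(a,b)$ is contained in the orbit of $\alpha$. By transversality $\alpha$ is an isolated point of this set, and by scaling it is the only point. Since $(\Sigma\setminus0)/\CC^*$ is projective, we also have $(\alpha'+\Sigma)\cap I(a,b)=\{\alpha'\}$ for $\alpha'$ near $\alpha$. Any extension of such an $\alpha'$ is of the form $g^*(\alpha'+\eta)$ with $\alpha'+\eta\in I(a,b)$. Thus $\eta=0$ and the extension is trivial. The last claim follows because there are countably many $b$.
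\end{proof}

\section{Stability}

\subsection{Foliations as pullbacks}

The idea is that an integrable form cannot involve the generators $\theta$ of Proposition \ref{free}, because nothing can cancel $d\theta$ in the Frobenius condition. We give a statement which also covers complete intersections. Below, $\Omega_A^p$ is the $p$-th exterior power of the module of K\"ahler differentials.

\begin{teo}\label{affine}
For all $q$, $e$ and $c$ there is an integer $M\ge c+2$ with the following property. Let $(S,\Gamma)$ be as in Section 2.2, let $G$ be a tuple of at most $c$ bihomogeneous polynomials of positive weights at most $2e$ with $\sigma(G)\ge M$, and let $A=S/(G)$. Let $\omega\in\Omega_A^q$ be a $\Gamma$-homogeneous form whose terms have weight at most $e$. Suppose that $\omega$ is non-zero and integrable on the smooth locus of $\Spec A$. Then
\[\omega=(f_1,\dots,f_m)^*\alpha,\qquad m\le M,\]
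where the $f_i\in A$ are algebraically independent and bihomogeneous of weights at most $e$, and $\alpha$ is an integrable polynomial form on $\CC^m$.
\end{teo}
\begin{proof}
We first express integrability by identities of bounded weight. Since $\sigma(G)\ge c+2$, the cone $\Spec A$ is a complete intersection which is smooth in codimension one. It is therefore normal, and $A$ is a domain. Choose a maximal minor $\delta$ of the Jacobian matrix of $G$ which is non-zero in $A$, with $\delta=1$ if $G$ is empty. Let $z_1,z_2,\dots$ be the variables not indexing its columns. The $p$-forms $dz_J$ are a basis of $\Omega_A^p[\delta^{-1}]$, so they span a free submodule $L^p\subseteq\Omega^p_A$. By Cramer's rule, $\delta^p\Omega_A^p\subseteq L^p$.

Write $\delta^q\omega=\sum h_Jdz_J$. We may assume that $h=h_{\{1,\dots,q\}}$ is non-zero. For $1\le i\le q$, let $\eta_i\in L^1$ be the contraction of $\delta^q\omega$ with the fields $\partial/\partial z_l$, $l\le q$, $l\ne i$, with the sign for which the coefficient of $dz_i$ is $h$. At a general point the $\eta_i$ span the conormal space of the foliation. Consequently
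\begin{equation}\label{frob}
h^{q-1}\delta^q\omega=\eta_1\wedge\dots\wedge\eta_q,\qquad\delta^{q+2}\,d\eta_i\wedge\omega=0.
\end{equation}
These identities hold in $\Omega_A^\bullet$, since they hold generically and their terms lie in $L^q$ and $L^{q+2}$. The elements $h$, $\delta$ and $\eta_i$ are $\Gamma$-homogeneous, with weights bounded in terms of $q$, $e$ and $c$.

Suppose that no $M$ works, and choose a counterexample $(S_j,\Gamma_j,G_j,\omega_j)$ for each $M=j\ge c+2$. The length and the weights of $G_j$ are the same for almost all $j$. By Lemma \ref{strong}, we can apply Proposition \ref{free} with the components $g_i$ of $(G_j)$ among the generators. The differential algebra
\[B=\BO/(g_i,dg_i)\]
is then free on the remaining generators. A sequence of $\Gamma_j$-homogeneous elements of $\Omega^\bullet_{A_j}$ of bounded weight defines an element of $B$, which is zero if and only if almost all its terms are zero. Indeed, the coefficients expressing membership in the ideal $(G_j,dG_j)$ can be taken $\Gamma_j$-homogeneous and of bounded weight. We thus obtain non-zero elements $\omega,h,\delta$ and $1$-forms $\eta_i$ in $B$ which satisfy \eqref{frob}.

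The functions in $B$ form a polynomial ring $B^0$. As a $B^0$-module, $B$ is free on the monomials in the other generators. Multiplication by a non-zero function therefore does not change which of these monomials occur in an element. By the first identity in \eqref{frob}, $\omega$ belongs to the subalgebra $B'$ generated by functions and $1$-forms. Write
\[\eta_i=\sum_f p_{i,f}\,df+\sum_{\theta\in\Theta}r_{i,\theta}\,\theta,\qquad p_{i,f},\,r_{i,\theta}\in B^0.\]
Then $d\eta_i-\sum r_{i,\theta}\,d\theta$ lies in $B'$. The coefficient of the generator $d\theta$ in the second identity of \eqref{frob} is thus $\delta^{q+2}r_{i,\theta}\,\omega$, and we conclude that all $r_{i,\theta}$ vanish. Using the first identity again, we see that $\omega$ is a polynomial in finitely many generators $f_1,\dots,f_m\in B^0$ and their differentials. Only generators of weight at most $e$ occur.

It follows that, for almost all $j$, we have $\omega_j=F_j^*\alpha_j$, where $F_j$ is an $m$-tuple of bihomogeneous elements and $\alpha_j$ is a polynomial form. Moreover $\delta^m df_1\wedge\dots\wedge df_m$ is non-zero in $B$. Its $j$-th term is therefore a non-zero element of the free module $L^m$ for almost all $j$. Hence $F_j$ is generically a submersion, which also implies that $\alpha_j$ is integrable. Taking $j\ge m$ gives a contradiction.
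\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Theorem \ref{affine} with $c=0$, taking $\Gamma$ to be the Picard group in the toric case. On $\PP^n$, the pullback $F^*$ is injective, preserves weights and commutes with $\ii_R$, so $\alpha\in I(a)$. A non-constant homogeneous factor of $\alpha$ would give one of $\omega$. Hence $\alpha\in I^\circ(a)$.
\end{proof}

\subsection{Irreducible components}

We work with the closed cones $I(a)$, and discard the forms which vanish in codimension one at the end. For an irreducible closed subset $C\subseteq I(a)$, let $P_n(C)\subseteq I_n$ be the closure of the set of pullbacks of elements of $C$ by maps $\CC^{n+1}\to\A_a$. It is irreducible. For $n'\ge n$, restriction to a linear subspace sends $P_{n'}(C)$ onto $P_n(C)$, since a linear projection provides a section.

Given another irreducible closed set $C'\subseteq I(a')$, we write
\[C\preceq C'\quad\text{if}\quad P_n(C)\subseteq P_n(C')\ \text{ for all }n.\]
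By the above, it suffices to check this for infinitely many $n$. We say that $C$ and $C'$ are \textit{equivalent} if $C\preceq C'\preceq C$. The sets
\[Z_b(C)=\{\beta\in I(b)\ :\ \{\beta\}\preceq C\}\]
are closed, and pullback by any map $\A_{b'}\to\A_b$ sends $Z_b(C)$ to $Z_{b'}(C)$. Note that $C'\preceq C$ if and only if $C'\subseteq Z_{a'}(C)$.

\begin{lema}\label{finite}
There are a tuple $u$, components $C_1,\dots,C_k$ of $I(u)$ and an integer $N$ such that $I_n=\bigcup P_n(C_i)$ for all $n$, with no inclusions between different $P_n(C_i)$ for $n\ge N$. Every irreducible closed $C\subseteq I(a)$ satisfies $C\preceq C_i$ for some $i$.
\end{lema}
\begin{proof}
Take $M$ from Theorem \ref{affine} with $c=0$, and let $u$ contain each of $1,\dots,e$ exactly $M$ times. Every element of $I_n$ is a pullback of an element of $I(u)$. Among the components of $I(u)$, choose one from each equivalence class which is maximal for $\preceq$. For $i\ne j$, the inclusion $P_n(C_i)\subseteq P_n(C_j)$ holds for only finitely many $n$. Finally, each $P_n(C)$ lies in some $P_n(C_i)$, and some $i$ occurs infinitely often.
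\end{proof}

We call $C$ \textit{maximal} if it is equivalent to one of the $C_i$. In that case $C\preceq C'$ implies that $C$ and $C'$ are equivalent. The next three propositions match the maximal classes with the primitive components.

\begin{prop}\label{exist}
Each $C_i$ is equivalent to a primitive component.
\end{prop}
\begin{proof}
Choose $C\subseteq I(a)$ equivalent to $C_i$, with $\dim\A_a$ as small as possible. By maximality we may assume that $C$ is a component of $I(a)$. For each $n$, Chevalley's theorem gives a dense open set $O_n\subseteq P_n(C)$ consisting of pullbacks of elements of $C$. A very general $\alpha\in C$ has the following two properties.
\begin{enumerate}
\item[(a)] For each $n$, some pullback of $\alpha$ lies in $O_n$.
\item[(b)] If $\alpha$ is a pullback of an element of a component $C'$ of some $I(b)$, then $C'$ is equivalent to $C$.
\end{enumerate}
For (b), it is enough to avoid the countably many sets $Z_a(C')$ which do not contain $C$. By (b) and the choice of $a$, the form $\alpha$ is not a pullback of an element of any $I(b)$ with $\dim\A_b<\dim\A_a$. In particular it is not a cone.

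Let $\beta\in I(a,b)$ be an extension of $\alpha$. By (b), all pullbacks of $\beta$ to $\CC^{n+1}$ lie in $P_n(C)$. By (a), some of them lie in $O_n$, and hence so does the general one. We can therefore write
\[F_n^*\beta=H_n^*\alpha_n,\qquad\alpha_n\in C,\quad\sigma(F_n)\ge n+1.\]
Corollary \ref{factor} gives $\beta=G^*\alpha_n$ for some $n$ and some map $G:\A_{a,b}\to\A_a$. Let $E(x)=G(x,0)$, so that $\alpha=E^*\alpha_n$. The map $E$ cannot factor through a space of smaller dimension, so it is an automorphism by Lemma \ref{endo}. Then $\beta=(E^{-1}\circ G)^*\alpha$ is a trivial extension.
\end{proof}

\begin{prop}\label{unique}
Two equivalent primitive components $C\subseteq I(a)$ and $C'\subseteq I(a')$ coincide.
\end{prop}
\begin{proof}
Under a dominant morphism of irreducible complex varieties, the image of the complement of countably many proper closed subsets contains a set of the same kind. This follows by comparing dimensions of fibres. Hence, for each $n$, a very general element of $P_n(C)=P_n(C')$ can be written as
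\[F_n^*\alpha_n=(F_n')^*\alpha_n',\qquad\sigma(F_n),\ \sigma(F_n')\ge n+1,\]
where $\alpha_n\in C$ and $\alpha_n'\in C'$ are not cones and lie on no other components. Applying Corollary \ref{factor} in both directions, for almost all $n$ we get maps $G$ and $G'$ with $\alpha_n=G^*\alpha'_n$ and $\alpha_n'=(G')^*\alpha_n$. By Lemma \ref{endo}, both $G'\circ G$ and $G\circ G'$ are automorphisms. Thus $G$ is an isomorphism and $a=a'$. Since automorphisms preserve components, $\alpha_n$ lies in $C'$, and so $C=C'$.
\end{proof}

For the converse we must exclude that the pullbacks of a non-extendable form lie on the boundary of a larger family. We do so by turning such a degeneration into an arc of extensions.

\begin{prop}\label{stable}
A component $C$ of $I(a)$ which contains a non-extendable form is maximal.
\end{prop}
\begin{proof}
By Lemma \ref{open} we can choose a non-extendable $\alpha\in C$ lying on no other component. Take $C_i\subseteq I(u)$ with $C\preceq C_i$, and suppose that $C_i\not\preceq C$. Let $B$ be a non-empty affine open subset of $C_i\setminus Z_u(C)$.

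Let $m=\dim\A_a$, and let $F\in\mathbf H_a$ have components
\[f_j=\sum_{l\equiv j\bmod m}z_l^{a_j},\qquad 1\le j\le m.\]
Its restriction $F_n$ to $\CC^{n+1}$ satisfies $\sigma(F_n)\ge\lfloor(n+1)/m\rfloor$. We have $F_n^*\alpha\in P_n(C_i)$ for all $n$, and $B$ is dense in $C_i$. Theorem \ref{limit} therefore provides $\beta_t\in B(\CC((t)))$ and $H_t=\sum_{k\ge-s}t^kH_k$ with
\[\lim_{t\to0}H_t^*\beta_t=F^*\alpha.\]
We may assume that $s\ge0$ also bounds the order of the pole of $\beta_t$. Put $\ell=se+1$. The pullback is linear in the form and has degree at most $e$ in the map. So, for a map with pole of order at most $s$, adding terms divisible by $t^\ell$ changes the pullback of $\beta_t$ by a multiple of $t$. In particular we may discard the $H_k$ with $k\ge\ell$.

Apply Corollary \ref{factor} to $F_n$ and the restrictions of $(H_{-s},\dots,H_{\ell-1})$. For some $n$ we obtain a dominant map $(F_n,Y_n):\CC^{n+1}\to\A_{a,b}$ and a Laurent polynomial $G_t=\sum_{k=-s}^{\ell-1}t^kG_k$ of maps $\A_{a,b}\to\A_u$, such that $H_t$ restricts to $G_t\circ(F_n,Y_n)$. Since $(F_n,Y_n)^*$ is injective, $G_t^*\beta_t$ has no pole and takes the value $\alpha$ at $t=0$. Now introduce coordinates $w$ on another copy of $\A_u$, and set
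\[\gamma_t=\big(G_t(x,y)+t^\ell w\big)^*\beta_t.\]
This is a $\CC[[t]]$-point of $I(a,b,u)$ with $\gamma_0=\alpha$.

By Lemma \ref{open}, all forms in a Zariski neighbourhood of $\gamma_0$ in $I(a,b,u)$ are trivial extensions of elements of $C$. This neighbourhood lies in $Z_{a,b,u}(C)$, so $\gamma_t$ is a point of $Z_{a,b,u}(C)$. But $\beta_t$ is the pullback of $\gamma_t$ by $w\mapsto(0,0,t^{-\ell}w)$. Hence $\beta_t$ is a $\CC((t))$-point of $Z_u(C)$, contrary to the choice of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By the three propositions, every primitive component of a cone $I(a)$ is equivalent to some $C_i$, and each $C_i$ is equivalent to exactly one primitive component. So there are finitely many primitive components $C$. By Lemma \ref{finite}, the sets $P_n(C)$ cover $I_n$ for all $n$, and they are its distinct components for $n\ge N$.

It remains to see which of them meet $I_n^\circ$. If $C$ does not meet $I^\circ(a)$, then the pullbacks of its elements lie in the closed set $I_n\setminus I_n^\circ$, and so does $P_n(C)$. Suppose instead that $\alpha\in C\cap I^\circ(a)$ and $n+1\ge2\dim\A_a$. The map with components $z_{2j-2}^{a_j}+z_{2j-1}^{a_j}$ is flat and is a submersion outside a set of codimension at least two. It therefore pulls $\alpha$ back to an element of $I_n^\circ$. We conclude by enlarging $N$ so that $N+1\ge2\dim\A_a$ for all primitive components.
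\end{proof}

\begin{ej}
Take $q=1$ and $e=4$. The six components found in \cite{CL} consist of pullbacks from $\PP(1,3)$, $\PP(2,2)$, $\PP(1,1,2)$, $\PP^2$ and $\PP^3$. The last space occurs twice, for the logarithmic foliations with four polar planes and for the exceptional foliation. By Theorem \ref{T3}, a smooth complete intersection whose dimension is large compared with its codimension also has exactly six components of codimension one foliations of degree two.
\end{ej}

\subsection{Complete intersections}

Let $X\subseteq\PP^{n+c}$ be a smooth complete intersection of dimension $n\ge2q+1$, with homogeneous coordinate ring $A=S/(G)$. As before, $\FF_q(X,e)$ parametrizes the integrable sections of $\Omega_X^q(e)$ with no zeros in codimension one. The following depth estimate is standard; compare \cite{Gr}.

\begin{lema}\label{depth}
For every $w$ we have $H^0(X,\Omega_X^q(w))=\{\omega\in(\Omega_A^q)_w:\ii_R\omega=0\}$. For $p\le q+2$, the module $\Omega_A^{q-1}\otimes_A\Omega_A^p$ is torsion-free.
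\end{lema}
\begin{proof}
The Jacobian map $A^c\to\Omega_S^1\otimes A$ is locally split injective away from the vertex. It gives a Koszul complex of free modules
\[0\to\operatorname{Sym}^pA^c\to\operatorname{Sym}^{p-1}A^c\otimes\Omega^1_S\to\dots\to A\otimes\Omega_S^p,\]
whose cokernel is $\Omega_A^p$ and which is a resolution away from the vertex. The ring $A$ has depth $n+1$. For $p\le n+1$, the acyclicity lemma shows that the complex is a resolution everywhere, so $\Omega_A^p$ has depth at least $n+1-p$. In particular $\Omega_A^q$ and $\Omega_A^{q-1}$ equal their modules of sections on the punctured cone, which proves the first claim. The same argument for the tensor product of two such complexes gives $\operatorname{depth}(\Omega_A^{q-1}\otimes\Omega_A^p)\ge n-2q\ge1$. This module is locally free away from the vertex, so it is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
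As in \cite{Fi}, the equations of large degree play no role. Let $G'$ consist of the equations of $X$ of degree at most $2e$, and let $A'=S/(G')$. The modules of differentials of $A$ and $A'$, and their tensor products, agree in weights at most $2e$. The cone which defines $\sigma(G')$ meets the remaining hypersurfaces at most in the origin, because $X$ is smooth. Its dimension is thus at most $c$, and $\sigma(G')\ge n+1$.

Let $I_X\subseteq H^0(X,\Omega_X^q(e))$ be the cone of integrable sections, and let $\omega\in I_X$ be non-zero. By Lemma \ref{depth} we regard $\omega$ as an element of $(\Omega_A^q)_e=(\Omega_{A'}^q)_e$. Let $\sum\omega'\otimes\omega''$ be its image under the comultiplication $\Omega^q\to\Omega^{q-1}\otimes\Omega^1$. Equations \eqref{int} express the vanishing of the tensors
\[\sum\omega'\otimes(\omega''\wedge\omega),\qquad\sum\omega'\otimes(\omega''\wedge d\omega).\]
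By Lemma \ref{depth} they vanish over $A$. They have weight $2e$, so they also vanish over $A'$. For large $n$, Theorem \ref{affine} applies to $A'$ and gives $\omega=F^*\alpha$, with $\alpha\in I(a)$ as in the proof of Theorem \ref{T1}. Lifting the components of $F$ to $S$, we get an element of $I_{n+c}$ which restricts to $\omega$. If $\omega$ has no zeros in codimension one, neither does this lift, since every hypersurface meets $X$ in codimension at most one. This proves the first claim.

Let $P_X(C_i)$ be the closure of the image of $P_{n+c}(C_i)$ in $I_X$. We have just shown that these irreducible sets cover $I_X$. Let $N$ be as in the proof of Theorem \ref{T2}. For $n$ large in terms of $N$, $e$ and $c$, the cone $\Spec A'$ contains a linear subspace $\Lambda\simeq\CC^{N+1}$. Indeed, enlarging a subspace of dimension at most $N$ by one vector imposes a bounded number of homogeneous equations on that vector. Restriction to $\Lambda$ defines a linear map $\rho$ on $H^0(X,\Omega_X^q(e))\subseteq\Omega_{A'}^q$, and
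\[\rho(P_X(C_i))=P_N(C_i).\]
There are therefore no inclusions among the $P_X(C_i)$, and they are the distinct components of $I_X$.

If $\omega\in I_X$ vanishes on a divisor, then $\omega=h\omega_1$ with $h\in A$ homogeneous of positive weight, since $\Pic X$ is generated by $\OO_X(1)$. It follows that $\rho(\omega)\notin I_N^\circ$. So if $P_N(C_i)$ meets $I_N^\circ$, then $P_X(C_i)$ contains a form without zeros in codimension one. Conversely, if it contains such a form, then $P_{n+c}(C_i)$ meets $I_{n+c}^\circ$. For $n+c\ge N$, the proof of Theorem \ref{T2} shows that these conditions on $P_N(C_i)$ and $P_{n+c}(C_i)$ are equivalent. This gives the required bijection.
\end{proof}

\subsection{Pullbacks of split foliations}

The hypotheses used in \cite{CP} and \cite{V} to control deformations also control extensions. Together with Proposition \ref{stable} and the proof of Theorem \ref{T2}, the next result proves the Corollary in the introduction.

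\begin{prop}
Let $\alpha\in I(a)$, and let $\xi$ be either $\alpha$ or $d\alpha$. If $\ker\xi\subseteq\mathcal T\A_a$ is locally free and $\codim S(\xi)\ge3$, then $\alpha$ is non-extendable.
\end{prop}
\begin{proof}
Let $\beta\in I(a,b)$ extend $\alpha$, and let $\tau$ be $\beta$ or $d\beta$ accordingly. In both cases $\tau$ is an integrable $p$-form, with $p=q$ or $q+1$. Grade forms by their \textit{order}, that is, their total degree in $y$ and $dy$. The part of $\tau$ of order zero is $\xi$, and so $\tau$ has no zeros in codimension one. On $O=\A_a\setminus S(\xi)$ we have $H^1(O,\ker\xi)=0$ by the hypotheses.

We construct a vector field of weight zero
\[v=\sum_j y_j\frac{\partial}{\partial y_j}+\sum_i v_i\frac{\partial}{\partial x_i},\qquad v_i\in(y),\]
such that $\ii_v\tau=0$. Start with all $v_i=0$, and suppose that the lowest term of $\ii_v\tau$ has order $k$, necessarily positive. Near a point of $O\times\{0\}$, some $p$ of the fields $\partial/\partial x_i$ span a complement of $\ker\tau$, and $\ii_v\tau=\ii_Z\tau$ for a combination $Z$ of them. Comparing lowest terms, we see that the part of order $k$ of $\ii_v\tau$ is $\sum_{|\mu|=k}y^\mu\zeta_\mu$, where each $\zeta_\mu$ is, locally on $O$, a contraction of $\xi$. By the vanishing of $H^1$ and Hartogs' theorem, $\zeta_\mu=\ii_{Z_\mu}\xi$ for a polynomial vector field $Z_\mu$ on $\A_a$. We may take $y^\mu Z_\mu$ of weight zero. Replacing $v$ by $v-\sum y^\mu Z_\mu$ raises the order of $\ii_v\tau$. Since orders are at most $e$, the process ends with $\ii_v\tau=0$.

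In each weight, $v$ acts on the ideal $(y)$ by a triangular matrix with positive diagonal entries. As $v(x_i)\in(y)$, there are polynomials $G_i\equiv x_i\bmod(y)$ of weight $a_i$ with $v(G_i)=0$. In the coordinates $(G,y)$ we have $v=\sum y_j\partial/\partial y_j$, so the Lie derivative $\mathcal L_v$ multiplies each term by its order. Integrability and $\ii_v\tau=0$ give $\mathcal L_v\tau=g\tau$, where $g$ is regular outside $S(\tau)$. Thus $g$ is a polynomial of weight zero, hence a constant, and the part of order zero shows that $g=0$. It follows that $\tau=G^*\xi$. If $\xi=d\alpha$, we contract with $R$. In both cases $\beta=G^*\alpha$.
\end{proof}

\begin{ej}
Let $q\ge2$, and let $\alpha$ define a foliation on a toric variety $X$ which satisfies the hypotheses of \cite[Theorem 2]{V}. In Cox coordinates, $\alpha$ is the contraction of the volume form by polynomial vector fields, and it vanishes only in codimension at least $3$. Hence its kernel is free. Any homomorphism $\Pic X\to\mathbb Z$ which is positive on the invariant divisors gives weights $a$ for which $\alpha$ defines a foliation on $\PP(a)$, and the Corollary applies to each component containing it. For $X=\PP^m$ and $a=(\nu,\dots,\nu)$, we obtain that the pullbacks of the corresponding components of \cite{CP} by rational maps $\PP^n\dashrightarrow\PP^m$ of any given degree $\nu$ fill out irreducible components for large $n$.
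\end{ej}

\begin{thebibliography}{BDES2}\small

\bibitem[AH]{AH} T. Ananyan, M. Hochster, \textit{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. 33 (2020).

\bibitem[ACM]{ACM} C. Araujo, M. Corr\^ea, A. Massarenti, \textit{Codimension one Fano distributions on Fano manifolds}, Commun. Contemp. Math. 20 (2018).

\bibitem[AD]{AD} C. Araujo, S. Druel, \textit{Characterization of generic projective space bundles and algebraicity of foliations}, Comment. Math. Helv. 94 (2019).

\bibitem[BDES1]{BDES1} A. Bik, J. Draisma, R. Eggermont, A. Snowden, \textit{The geometry of polynomial representations}, arXiv:2105.12621.

\bibitem[BDES2]{BDES2} A. Bik, J. Draisma, R. Eggermont, A. Snowden, \textit{Uniformity for limits of tensors}, arXiv:2305.19866.

\bibitem[CL]{CL} D. Cerveau, A. Lins Neto, \textit{Irreducible components of the space of holomorphic foliations of degree two in $\mathbb{CP}(n)$, $n\ge3$}, Ann. of Math. 143 (1996).

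\bibitem[CLE]{CLE} D. Cerveau, A. Lins Neto, S. J. Edixhoven, \textit{Pull-back components of the space of holomorphic foliations on $\mathbb{CP}(n)$, $n\ge3$}, J. Algebraic Geom. 10 (2001).

\bibitem[CLP]{CLP} R. C. da Costa, R. Lizarbe, J. V. Pereira, \textit{Codimension one foliations of degree three on projective spaces}, Bull. Sci. Math. 174 (2022).

\bibitem[CSL]{CSL} W. Costa e Silva, A. Lins Neto, \textit{Pull-back components of the space of foliations of codimension $\ge2$}, arXiv:1607.06744.

\bibitem[CP]{CP} F. Cukierman, J. V. Pereira, \textit{Stability of holomorphic foliations with split tangent sheaf}, Amer. J. Math. 130 (2008).

\bibitem[CPV]{CPV} F. Cukierman, J. V. Pereira, I. Vainsencher, \textit{Stability of foliations induced by rational maps}, Ann. Fac. Sci. Toulouse Math. 18 (2009).

\bibitem[dM]{dM} A. S. de Medeiros, \textit{Singular foliations and differential $p$-forms}, Ann. Fac. Sci. Toulouse Math. 9 (2000).

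\bibitem[Dr]{Dr} J. Draisma, \textit{Topological noetherianity of polynomial functors}, J. Amer. Math. Soc. 32 (2019).

\bibitem[ESS]{ESS} D. Erman, S. V Sam, A. Snowden, \textit{Big polynomial rings and Stillman's conjecture}, Invent. Math. 218 (2019).

\bibitem[Fi]{Fi} M. G. Figueira, \textit{Extensions and restrictions of holomorphic foliations}, arXiv:2212.02237.

\bibitem[FKLM]{FKLM} M. Figueira, C. Kuster, R. Lizarbe, A. Muniz, \textit{Degree-one foliations on complete intersections}, arXiv:2507.08090.

\bibitem[GMQV]{GMQV} J. Gargiulo Acea, A. Molinuevo, F. Quallbrunn, S. Velazquez, \textit{Stability of pullbacks of foliations on weighted projective spaces}, arXiv:2212.12974.

\bibitem[Gr]{Gr} G.-M. Greuel, \textit{Der Gau\ss-Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten}, Math. Ann. 214 (1975).

\bibitem[J]{J} J.-P. Jouanolou, \textit{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

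\bibitem[LPT]{LPT} F. Loray, J. V. Pereira, F. Touzet, \textit{Foliations with trivial canonical bundle on Fano 3-folds}, Math. Nachr. 286 (2013).

\bibitem[PV]{PV} P. Perrella, S. Velazquez, \textit{Extendability of foliations}, arXiv:2411.04039.

\bibitem[V]{V} S. Velazquez, \textit{Toric foliations with split tangent sheaf}, Bull. Sci. Math. 175 (2022).

\end{thebibliography}

\end{document}
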